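\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\bk}{\Bbbk}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_{\mathbf m}}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calU}{\mathcal U}
\newcommand{\wN}{\widetilde{\mathcal N}}
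\newcommand{\wS}{\widetilde S}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\frakb}{\mathfrak b}
\newcommand{\frakd}{\mathfrak d}
\newcommand{\frakl}{\mathfrak l}
\newcommand{\frakm}{\mathfrak m}
\newcommand{\frakz}{\mathfrak z}
\newcommand{\frakS}{\mathfrak S}
\newcommand{\sfg}{\mathsf g}
\newcommand{\sfu}{\mathsf u}
\newcommand{\one}{\mathbf 1}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\HOM}{\mathrm{HOM}}
\newcommand{\EXT}{\mathrm{EXT}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fg}{\mathrm{fg}}

\title[Koszul duality for non-restricted representations]{Koszul duality for non-restricted representations of semi-simple Lie algebras}
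\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\frakg$ be the Lie algebra of a simple, simply-connected group $G$ in characteristic $p$, and let $e\in\frakg$ be nilpotent. For $p\gg0$ we identify the Koszul dual of the category of $\frakg$-modules with regular Harish-Chandra character and Frobenius character near $e$ in a Slodowy slice. It is the principal block of a restricted Lie algebra in the Verlinde category, namely the semisimplification of $\frakg$ along $e$. The case $e=0$ is a theorem of Riche, and the general case answers a question of Bezrukavnikov and Mirkovi\'c. For all $p>2\dim G$ we prove that this block is derived equivalent, after a regrading, to coherent sheaves on the Slodowy variety, and that the cohomology of the restricted Lie algebra is the ring of functions on the nilpotent Slodowy slice.
\end{abstract}

\maketitle

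\tableofcontents

\section*{Introduction}

\subsection{}

Let $G$ be a simple, simply-connected group over an algebraically closed field $\bk$ of large characteristic $p$, with Lie algebra $\frakg$, and let $\lambda$ be a regular integral weight. In \cite{Ri}, Riche discovered a Koszul duality between two categories of $\frakg$-modules. The first consists of the modules over the central reduction $(\calU\frakg)^\lambda$ with generalized Frobenius character $0$. The second is a regular block of the restricted enveloping algebra $(\calU\frakg)_0$, whose Koszulity goes back to \cite{AJS}.

In the representation theory of $\frakg$ one must allow any nilpotent element $e\in\frakg\cong\frakg^*$ as Frobenius character. The first category has an evident analogue. Let $S$ be the Slodowy slice at $e$, and let $\Mod^{\fg}_e((\calU\frakg)^\lambda_S)$ be the category of finitely generated $(\calU\frakg)^\lambda$-modules on which the Frobenius center acts through $\bk[S]$, with generalized character $e$. In their proof of Lusztig's conjectures on non-restricted modules, Bezrukavnikov and Mirkovi\'c show that this category is governed by a Koszul ring for $p\gg0$. They raise the problem of interpreting the dual ring when $e\neq0$ (see \cite[\S5.5]{BM}).

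The reduced enveloping algebra $(\calU\frakg)_e$ cannot be the answer. For $e$ regular the dual ring is $\bk$, whereas the regular blocks of $(\calU\frakg)_e$ are not semi-simple. We show that the answer is always a \emph{restricted} enveloping algebra, provided one leaves the category of vector spaces.

\subsection{}

The Verlinde category $\Ver_p$ is the semisimplification of the category of tilting $\SL_2$-modules. It is a symmetric tensor category containing the super vector spaces; we write $\Pi$ for the odd line. A homomorphism $\SL_2\to G$ attached to $e$ gives a symmetric monoidal functor $\Phi$ from tilting $G$-modules to $\Ver_p$, which discards the Jordan blocks of $e$ of size $p$. Thus
\[ \sfg_e:=\Phi(\frakg) \]
is a Lie algebra in $\Ver_p$. It has a restricted enveloping algebra $\sfu_e$, which for $e=0$ is $(\calU\frakg)_0$. By the principal block of $\sfu_e$ we mean the sum of the blocks of the trivial modules $\one$ and $\Pi$. Our main result is the following (see Theorem \ref{thm:koszul}).

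\begin{quote}\itshape
Assume $p\gg0$. For every nilpotent $e$, the category $\Mod^{\fg}_e((\calU\frakg)^\lambda_S)$ and the principal block of $\sfu_e$ are governed by dual Koszul rings. Simple $\frakg$-modules with central character $(\lambda,e)$ correspond to indecomposable projective $\sfu_e$-modules.
\end{quote}

\subsection{}

As in \cite{BM}, the bound on $p$ is not explicit, and in view of \cite{Wi} one should not expect a polynomial one. A large part of the duality holds in a much wider range, however. Let $\calN$ be the nilpotent cone, $\wS$ the preimage of $S$ in the Springer resolution, and $\calB_e\subset\wS$ the Springer fiber. We prove (see Theorem \ref{thm:derived} and Corollary \ref{cor:cohomology}):

\begin{quote}\itshape
Assume $p>2\dim G$. The principal block of $\sfu_e$ has a graded version, whose derived category is $\calD^b\Coh^{\Gm}(\wS)$. The block has $\dim H^\bullet(\calB_e)$ simple objects up to parity. The cohomology ring of $\sfu_e$ is $\bk[S\cap\calN]$.
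\end{quote}

For $e=0$ the last assertion is the theorem of Friedlander--Parshall and Andersen--Jantzen (\cite{FP,AJ}). For $e$ subregular the cohomology ring is that of a Kleinian singularity. For $G=\SL_n$ the Lie algebras $\sfg_e$ are of the form $\mathfrak{sl}(X)$ with $X\in\Ver_p$. Singular blocks are not considered in this paper.

\subsection{}

The key point is a formula for morphisms (see Theorem \ref{thm:key}). If $T,T'$ are tilting $G$-modules and $G_1$ is the Frobenius kernel of $G$, the space of even and odd $\sfg_e$-morphisms from $\Phi(T)$ to $\Phi(T')$ is the degree zero part of
\[ \Ext^\bullet_{G_1}(T,T')\otimes_{\bk[\frakg]}\bk[S] \]
for the Kazhdan grading. In this sense, semisimplification along $e$ is Koszul dual to restriction to the slice at $e$.

To prove the formula we compare the derived fiber of $H^\bullet(G_1,T)$ at $e$ with the Chevalley--Eilenberg complex of $\sfg_e$. That complex lives in degrees $0,\dots,\dim G$. Its lower end gives the formula, and its upper end gives a criterion for projectivity. The remaining arguments take place on $\wS$.

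\subsection{}

We rely on three earlier results: the functor of Achar and Riche (\cite{AR}, a modular version of \cite{ABG}), the theorem of Achar and Hardesty on the cohomology of tilting modules (\cite{AH}), and, for $p\gg0$, the description of simple exotic sheaves in \cite{Be,BM}.

The construction of Lie algebras by semisimplification is not new; see \cite{Os,Et,Ka}, and \cite{Ve} for the groups $\mathrm{GL}(X)$. The Chevalley--Eilenberg cohomology of linearly reductive Lie algebras in $\Ver_p$, such as $\sfg_e$ for $e$ regular, is studied in \cite{EH}. For quantum groups, Coulembier, Etingof and Ostrik attach tensor categories to nilpotent orbits by taking abelian envelopes of quotients of the category of tilting modules (\cite{CEO}). To our knowledge, the expectation that Slodowy slices describe the cohomology of those categories is due to Ostrik and Utiralova (\cite{OU}). Corollary \ref{cor:cohomology} establishes a modular counterpart.

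\subsection{Organization of the paper}

Section \ref{sec:ver} introduces $\sfu_e$ and locates its projective modules inside tilting modules. Section \ref{sec:slice} proves the key point. In section \ref{sec:coh} we represent the projective modules by complexes on $\wS$, and in section \ref{sec:derived} we deduce the derived equivalence. Koszul duality is obtained in section \ref{sec:koszul}.

\section{Restricted Lie algebras in the Verlinde category}\label{sec:ver}

Here we define the category of $\sfu_e$-modules and prove a Burnside theorem for it.

\subsection{Notation}\label{ss:notation}

We put $D:=\dim G$, and assume throughout that
\[ p>2D. \]
We identify $\frakg$ with $\frakg^*$ by the Killing form. Fix a nilpotent $e\in\frakg$. Let $H:=\SL_2$, and let $\varphi:H\to G$ be an optimal homomorphism for $e$ (\cite{Mc}). Thus $d\varphi$ sends the standard basis of $\mathfrak{sl}_2$ to a triple $(e,h,f)$, and the restriction $\check\varphi$ of $\varphi$ to the diagonal torus is a cocharacter associated to $e$. We take all these data to be defined over $\mathbb F_p$, and omit Frobenius twists of varieties.

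As an $H$-module, $\frakg$ is a direct sum of simple modules $L(w_1),\dots,L(w_s)$, with $w_a<p-2$ and
\begin{equation}\label{eq:sum} \textstyle\sum_a (w_a+1)=D. \end{equation}
Let $S:=e+\frakg^f$. The action map $G\times S\to\frakg$ is smooth, and $S$ meets $\overline{G\cdot e}$ only at $e$. Let $\wN\to\frakg$ be the Springer map and $\wS:=S\times_\frakg\wN$. This is a smooth variety with trivial canonical bundle.

We let $\Gm$ dilate $\frakg$ and $\wN$ so that linear functions on $\frakg$ have weight $2$. Through $t\mapsto(\check\varphi(t),t)\in G\times\Gm$ we obtain the Kazhdan action on $S$ and $\wS$. Then $\bk[S]$ is a polynomial ring with generators of degrees $w_a+2$. We denote by $\frakm\subset\bk[S]$ the ideal of $e$.

\subsection{Semisimplification}\label{ss:semisimplification}

The category $\Ver_p$ is the quotient of the category of tilting $H$-modules by the negligible morphisms (see \cite{Os}). Its simple objects are the images of $L(0),\dots,L(p-2)$. The first is the unit $\one$ and the last is $\Pi$. We have $\Pi\otimes\Pi\cong\one$. The other indecomposable tilting $H$-modules are projective over the Frobenius kernel of $H$, and are sent to $0$.

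\begin{lem}
Tilting $G$-modules restrict along $\varphi$ to tilting $H$-modules.
\end{lem}

\begin{proof}
Tensor products of tilting modules are tilting, so it is enough to treat $T(\omega)$ for $\omega$ a fundamental weight. The dominant conjugate of $\check\varphi$ takes values at most $2$ on simple roots. Hence the weights of $H$ on $T(\omega)$ are at most $\langle\omega,2\rho^\vee\rangle$, which is at most $2D$ in every type. An $H$-module whose weights are less than $p$ is tilting.
\end{proof}

We obtain an additive symmetric monoidal functor $\Phi$ from tilting $G$-modules (or $H$-modules) to $\Ver_p$. The object $\sfg=\sfg_e:=\Phi(\frakg)$ inherits a bracket, and $\Hom(\one,\sfg)$ is the restricted subalgebra $\frakz:=\frakg^H$ of $\frakg$.

\begin{defin}
The Hopf algebra $\sfu=\sfu_e$ is the quotient of the enveloping algebra of $\sfg$ by the relations $z^p=z^{[p]}$ for $z\in\frakz$. We denote by $\calC$ the category of $\sfu$-modules in $\Ver_p$, and by $\calC_0$ the sum of the blocks of $\one$ and $\Pi$ (which may coincide).
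\end{defin}

The symmetric algebra of a simple object of $\Ver_p$ other than $\one$ vanishes in degrees $\geq p$ (\cite{EOV}). The associated graded of $\sfu$ is a quotient of
\[ \overline{\mathrm S}:=\mathrm S(\sfg)/(z^p,\ z\in\frakz), \]
so $\sfu$ has finite length. Hence $\calC$ is a finite tensor category, and its projective and injective objects coincide (\cite{EO}).

For $M,N$ in $\calC$ or in $\Ver_p$ we set
\[ \HOM(M,N):=\Hom(M,N)\oplus\Hom(M,\Pi\otimes N), \]
and we define $\EXT$ similarly.Each $\Phi(T)$ is an object of $\calC$. Let $\calT\subset\calC$ be the closure of these objects under sums, summands and $\Pi\otimes(-)$. It is stable under tensor products and duals.

\subsection{Projective modules}

Objects of $\Ver_p$ are regarded as $\sfu$-modules with trivial action. The next proof adapts Rieffel's argument (\cite{Rf}).

\begin{prop}\label{prop:burnside}
Every indecomposable projective object of $\calC$ is a summand of $\Phi(T)\otimes V$, for some tilting $G$-module $T$ and some simple $V\in\Ver_p$.
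\end{prop}

\begin{proof}
Let $J\subset\sfu$ be the common annihilator of the modules $\sfg^{\otimes n}$, $n\geq0$. It is a bi-ideal, so we have a surjection of graded bialgebras $\overline{\mathrm S}\to\gr(\sfu/J)$. The Killing form splits the map $\frakg\to\End(\frakg)$, so $\sfg$ acts faithfully on itself. Therefore our surjection is injective in degree $1$.

Now $\overline{\mathrm S}$ is a tensor product of Hopf algebras, each generated in degree $1$ and concentrated in degrees $<p$. So its primitives lie in degree $1$. The lowest degree part of the kernel would be primitive, hence the kernel vanishes and $J=0$.

It follows that $\sfu$ embeds, as a left module, in a finite sum of modules $\sfg^{\otimes n}\otimes V$. The same is then true of any projective object. Since projectives are injective, the embedding splits.
\end{proof}

\begin{cor}\label{cor:burnside}
An indecomposable projective object of $\calC$ which admits a non-zero morphism to or from an object of $\calT$ belongs to $\calT$. In particular $\calT$ contains the injective hull of each of its objects.
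\end{cor}

\begin{proof}
The Casimir element of $\mathfrak{sl}_2$ acts on $\Phi(T)$ through the action of $\sfg$, so it kills the $\sfg$-invariants. It acts on $L(m)$ by $m(m+2)/2$, which is non-zero for $0<m<p-2$. Hence the invariants in an object of $\calT$ form a sum of copies of $\one$ and $\Pi$. So there are no morphisms, in either direction, between $\Phi(T')$ and $\Phi(T)\otimes V$ when $V$ is simple and different from $\one$ and $\Pi$. Apply Proposition \ref{prop:burnside}.
\end{proof}

\section{Cohomology of $G_1$ along the slice}\label{sec:slice}

The goal of this section is to express the morphisms and the projective objects of $\calT$ through the cohomology of $G_1$.

\subsection{Cohomological description of $\Phi$}

The following convention applies to all the cohomology groups in this section. A class of cohomological degree $n$, on which the diagonal torus of $H$ acts with weight $pj$, is said to have \emph{degree} $n+j$ and \emph{parity} $j$ mod $2$.

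Let $\frakb\subset\mathfrak{sl}_2$ be the upper triangular subalgebra and $u(\frakb)$ its restricted enveloping algebra. Then $H^\bullet(u(\frakb),\bk)=\bk[x]$, where $x$ has cohomological degree $2$ and weight $-2p$. So $x$ is even of degree $0$. For a bounded complex $M$ of $H$-modules we put
\[ \tau(M):=H^\bullet(u(\frakb),M)/(x-1). \]
Setting $x=1$ is an exact operation on graded $\bk[x]$-modules, so $\tau$ is a cohomological functor.

\begin{lem}\label{lem:tau}
If $M$ is a tilting $H$-module, $\tau(M)$ is concentrated in degree $0$. There is a natural isomorphism $\tau(M)\cong\HOM(\one,\Phi(M))$, which takes cup products to tensor products.
\end{lem}

\begin{proof}
The functor $\tau$ kills projective $u(\frakb)$-modules. Let $0\leq m\leq p-2$. The cohomology of the first Frobenius kernel of the root subgroup, with coefficients in $L(m)$, is one-dimensional in each cohomological degree. It has weight $m-2ap$ in cohomological degree $2a$, and weight $-m-2-2ap$ in cohomological degree $2a+1$. Only the weights divisible by $p$ contribute to $\tau$. So $\tau(L(m))$ is an even line for $m=0$, an odd line for $m=p-2$, and zero otherwise. Both lines are in degree $0$.

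In the stable category of $u(\frakb)$-modules with compatible torus action, $L(p-2)$ is the syzygy of $\bk$ twisted by the weight $-p$. Thus the two parts of $\tau(M)$ are the spaces of stable morphisms to $M$ from $\bk$ and from $L(p-2)$. The natural maps to these spaces from $\Hom_H(\bk,M)$ and $\Hom_H(L(p-2),M)$ give the isomorphism, by the computation above. Finally, the cup product is the tensor product of stable morphisms.
\end{proof}

Let $T$ be a tilting $G$-module, and consider the Chevalley--Eilenberg complex $C^\bullet(T):=\Lambda^\bullet\frakg^*\otimes T$. Its terms are tilting, because $D<p$. Set
\[ \CE(T):=\tau(C^\bullet(T)). \]
By Lemma \ref{lem:tau}, this is the cohomology of the complex obtained by applying $\HOM(\one,\Phi(-))$ to each term. The last differential of $C^\bullet(T)$ is, up to sign, the action map $\frakg\otimes T\to T$. Hence $\CE^n(T)=0$ unless $0\leq n\leq D$, and
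\begin{equation}\label{eq:ends}
\CE^0(T)=\HOM_\calC(\one,\Phi(T)),\qquad \CE^D(T)=\HOM_\calC(\Phi(T),\one)^*.
\end{equation}

\subsection{A spectral sequence}

By \cite{FP,AJ}, the Hochschild map $\frakg^*\to H^2(G_1,\bk)$ induces an isomorphism $\bk[\calN]\cong H^\bullet(G_1,\bk)$. Moreover $H^\bullet(G_1,T)$ is a finitely generated $G\times\Gm$-equivariant $\bk[\frakg]$-module. We define
\[ \bbH(T):=H^\bullet(G_1,T)\otimes_{\bk[\frakg]}\bk[S],\qquad \bbH(T,T'):=\bbH(T^*\otimes T'). \]
The degree and the parity descend to these quotients. They are finitely generated graded $\bk[S]$-modules, and the Yoneda product gives them a $\bk[S]$-bilinear composition.

\begin{prop}\label{prop:ss}
There is a spectral sequence, compatible with cup products,
\[ E_3=\bigoplus_{m=0}^{s}\Tor_m^{\bk[S]}(\bbH(T),\bk)\ \Longrightarrow\ \CE(T). \]
The part of $\Tor_m$ of internal degree $t$ has total degree $t-m$. The differentials raise the total degree by $1$ and decrease $m$. In degree $0$, the edge map $\bbH^0(T)\to\CE^0(T)\subset\tau(T)$ is given by restriction to $u(\frakb)$.
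\end{prop}

\begin{proof}
Let $\frakl:=\frakg\times\frakb$, acting on $T$ through the first factor, and let $\frakd:=\{(d\varphi(y),y)\mid y\in\frakb\}$. Consider the Hopf algebra
\[ \Gamma:=\calU\frakl/(y^p-y^{[p]},\ y\in\frakd). \]
Since $\frakl=\frakg\rtimes\frakd$, we have $\Gamma\cong\calU\frakg\rtimes u(\frakb)$. The Koszul resolution of $\bk$ over $\calU\frakg$ gives
\[ H^\bullet(\Gamma,T)\cong H^\bullet(u(\frakb),C^\bullet(T)). \]

The image in $\Gamma$ of the Frobenius center of $\calU\frakl$ is the symmetric algebra of $(\frakl/\frakd)^{(1)}$. This is a central Hopf subalgebra which acts trivially on $T$. The algebra $\Gamma$ is free over it, and the quotient is $u(\frakl)=u(\frakg)\otimes u(\frakb)$. So we have a multiplicative, torus-equivariant Hochschild--Serre spectral sequence
\[ E_2=H^\bullet(G_1,T)\otimes\bk[x]\otimes\Lambda^\bullet(\frakd^\perp)\ \Longrightarrow\ H^\bullet(\Gamma,T). \]
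By naturality with respect to $\calU\frakl\to\Gamma$, the transgression on $\frakd^\perp\subset\frakl^*$ is the Hochschild map of $\frakl$. Now $\frakd^\perp=\{(\xi,-\xi\circ d\varphi)\mid\xi\in\frakg^*\}$. Normalizing $x$ suitably, we obtain
\[ d_2(\xi)=\xi-\xi(e)\,x. \]

Set $x=1$. The abutment becomes $\CE(T)$, and $(E_2,d_2)$ becomes the Koszul complex of the point $e\in\frakg$ with coefficients in $H^\bullet(G_1,T)$. So $E_3$ consists of the groups $\Tor_m^{\bk[\frakg]}(H^\bullet(G_1,T),\bk_e)$. As $G\times S\to\frakg$ is flat, $G$-equivariant modules are Tor-independent of $\bk[S]$. Hence these are the groups in the statement.

An element of $\frakd^\perp$ has cohomological degree $1$, while the corresponding linear function has cohomological degree $2$. This gives the rule for degrees. The edge map is inflation from $u(\frakl)$ to $\Gamma$, and restricting further to $u(\frakd)$ gives the last assertion.
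\end{proof}

\subsection{Morphisms}

\begin{thm}\label{thm:key}
Let $T,T'$ be tilting $G$-modules. Then $\bbH^n(T,T')=0$ for $n<0$. Restriction to $u(\frakb)$ induces an isomorphism
\[ \bbH^0(T,T')\xrightarrow{\sim}\HOM_\calC(\Phi(T),\Phi(T')), \]
compatible with parity, composition and tensor products.
\end{thm}

\begin{proof}
By duality it is enough to treat $\bbH(T)$. If this module is zero, so is $\CE(T)$, and we are done. Otherwise let $t_0$ be its lowest degree. The generators of $\bk[S]$ have degree at least $2$, so $\Tor_m$ lives in total degrees at least $t_0+m$.

Thus $E_3$ vanishes in total degrees below $t_0$, and in total degree $t_0$ it equals $\bbH^{t_0}(T)$, placed at $m=0$. No differential can enter or leave this term. Hence $\CE^n(T)=0$ for $n<t_0$, and the edge map $\bbH^{t_0}(T)\to\CE^{t_0}(T)$ is bijective.

Since $\CE$ vanishes in negative degrees, $t_0\geq0$. Whether $t_0=0$ or $t_0>0$, we get $\bbH^0(T)\cong\CE^0(T)$. Now use \eqref{eq:ends}. The compatibilities follow from Lemma \ref{lem:tau}.
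\end{proof}

In particular the idempotents of $\End_\calC(\Phi(T))$ act on $\bbH(T)$. So $\bbH(X)$ and $\bbH(X,Y)=\bbH(X^*\otimes Y)$ are defined for all $X,Y\in\calT$, with $\Pi$ acting by change of parity. Classes at $m=0$ are permanent cycles. By multiplicativity, the spectral sequence and the identifications \eqref{eq:ends} are therefore functorial on $\calT$.

\subsection{A criterion for projectivity}

\begin{lem}\label{lem:top}
Let $Z\in\calT$ be such that $\bbH(Z)$ is finite dimensional. Then $\bbH(Z)=\bbH^0(Z)$, and there is an isomorphism
\[ \HOM_\calC(\one,Z)\cong\HOM_\calC(Z,\one)^*, \]
natural on the full subcategory of such objects.
\end{lem}

\begin{proof}
We may assume $\bbH(Z)\neq0$; let $t_1$ be its highest degree. Compute $\Tor$ with the Koszul complex of $\bk[S]$, whose generators have total degrees $w_a+1$. By \eqref{eq:sum}, $E_3$ vanishes in total degrees above $t_1+D$. In total degree $t_1+D$ it equals $\bbH^{t_1}(Z)$ tensored with a fixed line, placed at $m=s$.

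No differential can enter or leave this term. So $\CE^{t_1+D}(Z)\cong\bbH^{t_1}(Z)$, which forces $t_1\leq0$. By Theorem \ref{thm:key} we get $\bbH(Z)=\bbH^0(Z)\cong\CE^D(Z)$, and we conclude by \eqref{eq:ends}.
\end{proof}

We need the following consequence of the main theorem of \cite{AH}, valid for $p$ larger than the Coxeter number: there is a tilting module $T_0$ such that the support of $H^\bullet(G_1,T_0)$ is $\overline{G\cdot e}$.

\begin{prop}\label{prop:proj}
An object $X\in\calT$ is projective in $\calC$ iff $\bbH(X,X)$ is finite dimensional. In this case $\bbH(X,Y)$ is concentrated in degree $0$ for every $Y\in\calT$.
\end{prop}

\begin{proof}
Assume $\bbH(X,X)$ is finite dimensional. Then a power of $\frakm$ kills $\mathrm{id}_X$, so $\bbH(X,Y)$ is finite dimensional for all $Y$. By Lemma \ref{lem:top} it is concentrated in degree $0$, and
\[ \HOM_\calC(X,Y)\cong\HOM_\calC(Y,X)^*, \]
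naturally in $Y\in\calT$. Take for $Y$ the injective hull of $X$, which is allowed by Corollary \ref{cor:burnside}. The map $\HOM_\calC(X,X)\to\HOM_\calC(X,Y)$ is injective. Dually, $\HOM_\calC(Y,X)\to\HOM_\calC(X,X)$ is surjective. So $X\to Y$ splits, and $X$ is projective.

Conversely, assume $X$ is projective. The module $\bbH(T_0)$ is non-zero and finite dimensional. By Lemma \ref{lem:top} it is concentrated in degree $0$, hence killed by $\frakm$. Choose a non-zero even or odd morphism $\iota:\one\to\Phi(T_0)$. It is injective since $\one$ is simple, so $\mathrm{id}_X\otimes\iota$ has a left inverse. Thus $\mathrm{id}_X$ factors through a class killed by $\frakm$, and $\bbH(X,X)$ is finite dimensional.
\end{proof}

\section{Projective modules and the Slodowy variety}\label{sec:coh}

We now translate section \ref{sec:slice} into the language of coherent sheaves, and show that the projective objects of $\calC_0$ give generators for the complexes on $\wS$ supported on $\calB_e$.

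\subsection{Review of \cite{AR,AHR,BMR,BM}}\label{ss:review}

For equivariant complexes, we write $\Ext^i(\calF,\calG)_d$ for the part of $\Gm$-weight $d$ of the non-equivariant $\Ext$-group. The shift $\langle1\rangle$ is normalized by $(M\langle1\rangle)_d=M_{d-1}$, and we put $\{1\}:=\langle1\rangle[1]$.

Let $\Rep_0(G)$ be the extended principal block of $G$. Its objects have no $\Ext_{G_1}$ with those of the remaining blocks. In \cite{AR} the authors construct a triangulated functor
\[ F:\calD^b\Coh^{G\times\Gm}(\wN)\to\calD^b\Rep_0(G) \]
with $F(\calO)=\bk$ and $F\circ\{1\}\cong F$. It is a degrading functor, and it takes tensoring by a $G$-module to tensoring by its Frobenius twist. Tensoring by $\bk[G]$, one obtains $G$-equivariant isomorphisms
\begin{equation}\label{eq:AR}
\bigoplus_{i+d=n}\Ext^i_{\wN}(\calF,\calG)_d\ \cong\ \Ext^n_{G_1}(F\calF,F\calG),
\end{equation}
compatible with composition.

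We call $\calS$ \emph{admissible} if $F(\calS)$ is a tilting module. We use the following two facts from \cite{AHR}, where such objects are studied as exotic parity sheaves.

(a) Every tilting module in $\Rep_0(G)$ is of the form $F(\calS)$.

(b) For each simple reflection $\delta$ of the affine Weyl group there is a wall-crossing functor $\frakS_\delta$ which preserves admissible objects.

The functors $\frakS_\delta$ were introduced in \cite[\S7.1]{Ri}. If $\delta$ is a finite simple reflection, with associated partial flag variety $G/P_\delta$, then $\frakS_\delta$ is pull-push along
\[ \wN\hookleftarrow T^*(G/P_\delta)\times_{G/P_\delta}G/B\to T^*(G/P_\delta) \]
and back, up to shifts and line bundles. The affine braid group acts on our categories, with the root lattice acting by line bundles. The generator attached to $\delta$ and its inverse each fit in a distinguished triangle with shifts of $\mathrm{Id}$ and $\frakS_\delta$. The kernels of all these functors are defined on $\wN\times_\frakg\wN$, and they also act on $\wS$, compatibly with restriction (\cite{BR}, \cite[\S1.3]{BM}).

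Finally, by \cite[\S\S1.5--1.6]{BM} there is a $\Gm$-equivariant tilting generator $\calE$ on $\wS$, with the following properties. The graded algebra $A_S:=\End(\calE)^{\op}$ is finite over $\bk[S]$ and has finite global dimension. For $\lambda$ regular integral,
\begin{equation}\label{eq:BM}
\Mod^{\fg}_e((\calU\frakg)^\lambda_S)\ \cong\ \Mod^{\fg}_0(A_S),
\end{equation}
where the right-hand side consists of the finitely generated modules on which $\frakm$ acts nilpotently. This category has $\dim H^\bullet(\calB_e)$ simple objects (\cite{BMR}).

\subsection{Comparison}

Let $\calD:=\calD^b\Coh^{\Gm}(\wS)$, for the Kazhdan action, and let $\calD_c\subset\calD$ be the subcategory of complexes supported on $\calB_e$. For $\calF,\calG\in\calD$ we give $\Ext^i(\calF,\calG)_w$ the \emph{total degree} $i+w$. The part of total degree $n$ of $\Ext^\bullet(\calF,\calG)$ is then
\[ \bigoplus_{m\in\bbZ}\Hom_\calD(\calF,\calG\{m\}[n]). \]

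The element $-1\in\Gm$ acts trivially on $\wN$ by dilation. Applying $\{1\}$ to the odd summand of an admissible object, we may and will assume that $-1$ acts trivially on it. Then only even $d$ occur in \eqref{eq:AR}.

\begin{prop}\label{prop:compare}
Let $\calS$ be admissible and $T=F(\calS)$. There is an algebra isomorphism
\[ \bbH(T,T)\ \cong\ \Ext^\bullet_{\wS}(\calS_{|\wS},\calS_{|\wS}) \]
which takes the degree to the total degree, and the parity to the Kazhdan weight mod $2$. It is compatible with decompositions of $\calS$ into direct sums.
\end{prop}

\begin{proof}
Let $E:=\Ext^\bullet_{G_1}(T,T)$. There are two central $G\times\Gm$-equivariant maps $\mu,\mu':\bk[\frakg]\to E$. The first is given by cup product, the second by \eqref{eq:AR} and the map $\wN\to\frakg$. The left-hand side in the statement is $E\otimes_\mu\bk[S]$. By flat base change along $G\times S\to\frakg$, the right-hand side is $E\otimes_{\mu'}\bk[S]$. We will not need to know that $\mu=\mu'$.

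\emph{First step}: the two maps agree up to nilpotents. Both are defined for $F(\calF)$, for any $\calF$, and are natural in $\calF$. If $\calF$ is a line bundle $\calO(\nu)$, the self-extension algebra is $\bk[\calN]$, whose degree $2$ part is the simple module $\frakg^*$. So $\mu=c_\nu\mu'$ on linear functions, for a scalar $c_\nu$, and $c_0\neq0$. If $\nu'-\nu$ is dominant, $\Hom(\calO(\nu),\calO(\nu'))$ is a non-zero torsion-free $\bk[\calN]$-module, and naturality gives $c_\nu=c_{\nu'}$. Hence all the $c_\nu$ are equal. After rescaling \eqref{eq:AR} we may assume they equal $1$.

The objects on which $\mu(\xi)-\mu'(\xi)$ is nilpotent for all $\xi\in\frakg^*$ form a thick subcategory. It contains the line bundles, so it contains every object.

\emph{Second step}: the two quotients are conjugate. Let $Y$ be the spectrum of the subalgebra of $E$ generated by the images of $\mu$ and $\mu'$. Then $E$ is an equivariant sheaf of algebras on $Y$, and $\mu,\mu'$ are equivariant maps $Y\to\frakg$ which agree on $Y_{\mathrm{red}}$. We must compare the restrictions of $E$ to $Y_S:=\mu^{-1}(S)$ and to $Y'_S:=\mu'^{-1}(S)$.

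Choose a smooth locally closed subvariety $M\subset G$ through $1$, stable under conjugation by $\check\varphi$, with tangent space $[\frakg,f]$. For instance, take the preimage of $[\frakg,f]$ near $1$ under an equivariant map $G\to\frakg$ whose differential at $1$ is the identity. The two maps $M\times S\to\frakg$ given by $(g,z)\mapsto g^{\pm1}z$ are \'etale along $\{1\}\times S$.

By infinitesimal lifting there is a unique morphism $g:Y_S\to M$, trivial on the reduced scheme, such that $g(y)^{-1}\mu'(y)\in S$. Then $y\mapsto g(y)^{-1}y$ maps $Y_S$ to $Y'_S$. Likewise there is a unique $g':Y'_S\to M$, trivial on the reduced scheme, with $g'(y')\mu(y')\in S$. By uniqueness, $y'\mapsto g'(y')y'$ is inverse to the previous map.

The equivariance of $E$ now gives an isomorphism between its two restrictions. This isomorphism fixes $G$-invariant elements, in particular the projectors onto summands of $\calS$. By uniqueness it commutes with the Kazhdan action and with $\check\varphi(-1)$. Since $d$ is even in \eqref{eq:AR}, the action of $\check\varphi(-1)$ is the parity of the Kazhdan weight.
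\end{proof}

\subsection{Complexes representing projective modules}\label{ss:complexes}

Let $\calS$ and $T$ be as above. Theorem \ref{thm:key} and Proposition \ref{prop:compare} give an isomorphism of finite dimensional algebras
\begin{equation}\label{eq:End}
\HOM_\calC(\Phi(T),\Phi(T))\ \cong\ \bigoplus_{m}\Hom_\calD(\calS_{|\wS},\calS_{|\wS}\{m\}),
\end{equation}
under which the parity is $m$ mod $2$.

For a finite dimensional graded algebra, indecomposable graded modules remain indecomposable when the grading is forgotten, and their grading is unique up to shift (\cite{GG}). So \eqref{eq:End} matches the indecomposable summands of $\Phi(T)$, up to $\Pi$, with those of $\calS_{|\wS}$, up to $\{1\}$. A complex lies in $\calD_c$ iff its self-extension algebra is finite dimensional. By Proposition \ref{prop:proj}, \emph{the projective summands correspond to the summands lying in $\calD_c$}.

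Let $P_1,\dots,P_r$ be, up to $\Pi$, the indecomposable projective objects of $\calC$ which occur in $\Phi(T')$ for some tilting $T'\in\Rep_0(G)$. By Corollary \ref{cor:burnside} and Theorem \ref{thm:key}, the list includes the projective cover of $\one$, and there are no morphisms between the $P_i$ and the other indecomposable projectives. So the $P_i$ and $\Pi\otimes P_i$ are the indecomposable projectives of a sum of blocks $\calC'_0\supset\calC_0$.

Using (a), fix $\calS$ such that $\calO$ is a summand of $\calS$ and each $P_i$ is a summand of $\Phi(F(\calS))$, up to $\Pi$. Let $\calP_i\in\calD_c$ correspond to $P_i$. Put $\calP:=\bigoplus_i\calP_i$ and
\[ B_e:=\Bigl(\bigoplus_m\Hom_\calD(\calP,\calP\{m\})\Bigr)^{\op}. \]

\begin{lem}\label{lem:P}
$\mathrm{(i)}$ The category $\calC'_0$ is equivalent to that of finite dimensional $\bbZ/2$-graded $B_e$-modules.

$\mathrm{(ii)}$ The space $\Ext^\bullet(\calP,\calS_{|\wS})$ is concentrated in total degree $0$. In particular, so is $\Ext^\bullet(\calP,\calP)$.

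$\mathrm{(iii)}$ If $\calS'$ is admissible, any indecomposable summand of $\calS'_{|\wS}$ which lies in $\calD_c$ is isomorphic to some $\calP_i\{m\}$.
\end{lem}

\begin{proof}
The equivalence in (i) is $\HOM_\calC(\bigoplus_iP_i,-)$, by \eqref{eq:End}. Assertion (ii) follows from Propositions \ref{prop:proj} and \ref{prop:compare}. For (iii), apply the correspondence above to $\calS\oplus\calS'$. Every projective summand of $\Phi(F(\calS'))$ already occurs in $\Phi(F(\calS))$, up to $\Pi$.
\end{proof}

\subsection{Generation}

By a \emph{line} in $G/B$ we mean a fiber of one of the maps $G/B\to G/P_\delta$. Two points of $\calB_e$ are joined by a chain of at most $\dim G/B$ lines contained in $\calB_e$. Indeed, each Borel subalgebra in a minimal gallery between them contains their intersection, hence contains $e$. And if two points of a line lie in $\calB_e$, then $e$ is in the nilradical of the corresponding parabolic subalgebra, so the whole line lies in $\calB_e$.

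\begin{prop}\label{prop:generation}
The object $\calP$ generates $\calD^b\Coh_{\calB_e}(\wS)$ as a thick subcategory. Moreover $\calC'_0=\calC_0$.
\end{prop}

\begin{proof}
Let $\calK\neq0$ be the thick subcategory generated by $\calP$. The object $\frakS_\delta(\calP_i)$ is supported on $\calB_e$, and is a summand of the restriction of the admissible object $\frakS_\delta(\calS)$. By Lemma \ref{lem:P}(iii), $\calK$ is stable under all the $\frakS_\delta$.

Hence $\calK$ is stable under the affine braid group, and so under tensoring by all powers of an ample line bundle. These powers generate $\calD^b\Coh(\wS)$, so $\calK$ is a tensor ideal. By Thomason's theorem (\cite{Th}), $\calK$ contains every complex whose support lies in the support of an object of $\calK$.

Let $Z\subset\calB_e$ be a closed subset which is the support of an object of $\calK$. Then $\calF:=\calO_Z\otimes\calE$ is in $\calK$. The thick subcategory generated by $\calF$ is a tensor ideal, so it contains the skyscraper $\calO_z$ for each $z\in Z$. If the line of type $\delta$ through $z$ lies in $\calB_e$, it is the support of $\frakS_\delta(\calO_z)$, so it lies in the support of $\frakS_\delta(\calF)$.

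Thus $\calK$ has an object whose support contains $Z$ and all the lines of $\calB_e$ which meet $Z$. After at most $\dim G/B$ such steps the support is $\calB_e$. This proves the first assertion.

If $B_e$ were a product of two algebras, $\calD^b\Coh_{\calB_e}(\wS)$ would be a sum of two non-zero orthogonal subcategories. The structure sheaf of the connected reduced variety $\calB_e$ is indecomposable, so it would lie in one of them. So would all skyscrapers, and the other subcategory would be zero. Hence $B_e$ is indecomposable, and $\calC'_0=\calC_0$.
\end{proof}

\section{The derived equivalence}\label{sec:derived}

We keep the assumption $p>2\dim G$, and describe $\calC_0$ in terms of $\wS$.

\subsection{Statement and proof}

Let $\Mod^{\fg,\gr}(B_e)$ be the category of finite dimensional $\bbZ$-graded $B_e$-modules. By Lemma \ref{lem:P}(i), reducing the grading mod $2$ gives a functor from it to $\calC_0$.

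\begin{thm}\label{thm:derived}
The functor $R\Hom(\calP,-)$ induces an equivalence
\[ \kappa:\calD^b\Coh^{\Gm}(\wS)\ \xrightarrow{\sim}\ \calD^b\Mod^{\fg,\gr}(B_e). \]
It takes $\{1\}$ to a shift of the grading, $\calD_c$ onto the perfect complexes, $\calP_i$ to a graded lift of $P_i$, and $\calO$ to a graded lift of $\one$.
\end{thm}

\begin{proof}
Regrade the dg-algebra $R\End(\calP)$ by total degree, keeping the Kazhdan weight as an internal grading. By Lemma \ref{lem:P}(ii) it is quasi-isomorphic to $B_e^{\op}$.

Let $\calD_{\mathrm{tor}}$ be the unbounded derived category of equivariant quasi-coherent complexes on $\wS$ supported on $\calB_e$. By Proposition \ref{prop:generation}, the objects $\calP\{m\}$ are compact generators of it. By \cite{Ke}, $R\Hom(\calP,-)$ is an equivalence from $\calD_{\mathrm{tor}}$ to the derived category of all graded $B_e$-modules. It identifies the compact objects, namely $\calD_c$ and the perfect complexes.

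On $\calD$, the functor $R\Hom(\calP,-)$ factors through local cohomology $R\Gamma_{\calB_e}:\calD\to\calD_{\mathrm{tor}}$. For $\calF,\calG\in\calD$, the complex $R\Hom(R\Gamma_{\calB_e}\calF,R\Gamma_{\calB_e}\calG)$ is the $\frakm$-adic completion of $R\Hom(\calF,\calG)$ in the category of graded modules. Finitely generated graded $\bk[S]$-modules are complete in this sense. So $\kappa$ is fully faithful.

For essential surjectivity, let $N\in\calD_{\mathrm{tor}}$ be such that $\Ext^\bullet(\calP,N)$ is finite dimensional. View $N$ as a complex of $\frakm$-torsion graded $A_S$-modules. By Proposition \ref{prop:generation}, $\Ext^\bullet(L,N)$ is finite dimensional for each simple module $L$. Since $A_S$ has finite global dimension, $N$ is represented by a minimal complex of injective torsion modules, and the socles of its terms compute the groups $\Ext^\bullet(L,N)$. So only finitely many indecomposable injectives occur. The canonical bundle of $\wS$ is trivial, so by Serre duality each of them is a shift of the local cohomology of a summand of $\calE$. Hence $N$ comes from $\calD$.

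The images of $\calP_i$ and $\calO$ are given by \eqref{eq:End} and Lemma \ref{lem:P}(ii).
\end{proof}

\subsection{Cohomology}

\begin{cor}\label{cor:cohomology}
Assume $p>2\dim G$.

$\mathrm{(i)}$ Up to $\Pi$, the principal block of $\sfu_e$ has $\dim H^\bullet(\calB_e)$ simple objects.

$\mathrm{(ii)}$ There is an isomorphism of graded algebras
\[ \EXT^\bullet_{\calC}(\one,\one)\ \cong\ \bk[S\cap\calN], \]
where the right-hand side has the Kazhdan grading.

$\mathrm{(iii)}$ For every $M\in\calC$, the module $\EXT^\bullet_\calC(\one,M)$ is finitely generated over this algebra.
\end{cor}

\begin{proof}
The Grothendieck group of $\calD_c$ is free over the ring of Laurent polynomials in $\langle1\rangle$. The $\calP_i$ form a basis, by Theorem \ref{thm:derived}, and so do graded lifts of the simple objects of \eqref{eq:BM}. This gives (i).

By Theorem \ref{thm:derived},
\[ \EXT^n_\calC(\one,\one)\ \cong\ \bigoplus_m\Hom_\calD(\calO,\calO\{m\}[n])\ =\ \bigoplus_mH^{m+n}(\wS,\calO)_{-m}. \]
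Base change from $R\Gamma(\wN,\calO)=\bk[\calN]$ gives $R\Gamma(\wS,\calO)=\bk[S\cap\calN]$, and (ii) follows.

For (iii) we may assume $M$ is a simple object of $\calC_0$. It has a graded lift, of the form $\kappa(\calF)$. Then $\EXT^\bullet_\calC(\one,M)\cong H^\bullet(\wS,\calF)$, which is finitely generated because $\wS\to S$ is proper.
\end{proof}

\section{Koszul duality}\label{sec:koszul}

It remains to identify the objects $\calP_i$ when $p$ is large.

\subsection{Simple modules correspond to projective modules}

Through the tilting bundle $\calE$, we regard graded $A_S$-modules as objects of $\calD$. By Corollary \ref{cor:cohomology}(i), the category \eqref{eq:BM} has $r$ simple objects. We denote them by $L_1,\dots,L_r$.

\begin{prop}\label{prop:simples}
Assume $p\gg0$, with a bound depending only on the root system. After renumbering the $\calP_i$ and applying powers of $\{1\}$, each $\calP_i$ is a graded lift of $L_i$.
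\end{prop}

\begin{proof}
We first work in characteristic $0$. The tilting bundle of \cite{BM} comes from an equivariant bundle on $\wN$; let $A$ be the corresponding algebra over $\bk[\calN]$. By \cite[\S6.2]{BM}, the simple exotic sheaves of \cite{Be} correspond to the intermediate extensions of irreducible equivariant $A$-modules on nilpotent orbits.

Consider such an object attached to the orbit of $e$. The slice $S$ meets the orbit closure transversally and only at $e$. So the restriction of the object to $\wS$ is a shift of a semi-simple module over the fiber of $A$ at $e$. Every simple module over this fiber occurs in one of these restrictions. Choose finitely many simple exotic sheaves which account for all the simple modules, for all orbits.

A simple exotic sheaf is a finite iterated extension of standard exotic sheaves shifted by powers of $\{1\}$, and likewise of costandard ones (\cite{Be}). Standard and costandard objects are defined over a localization of $\bbZ$, and $F$ sends their reductions to Weyl modules and induced modules (\cite{AR}). Hence, for $p\gg0$, our finitely many sheaves have admissible reductions. (This argument is taken from \cite{AHR}.)

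The decompositions of their restrictions to $\wS$ are defined over a localization of the ring of integers of a number field, so they persist in characteristic $p\gg0$. For such $p$, the simple modules over the finite dimensional fiber of $A$ at $e$ also reduce to a complete set of pairwise non-isomorphic simple modules.

Thus, for $p\gg0$, a cohomological shift of a graded lift of each $L_i$ is a summand of the restriction of an admissible object. By Lemma \ref{lem:P}(iii) this summand is some $\calP_j\{m\}$. A suitable power of $\{1\}$ removes the cohomological shift. Distinct $i$ give distinct $j$, and both indices take $r$ values.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{thm:koszul}
Assume $p\gg0$, with a bound depending only on the root system. Let $e\in\frakg$ be nilpotent and let $\lambda$ be a regular integral weight. There is a Koszul ring $K_e$, which is a $\bk[S]$-algebra, such that
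\[ \Mod^{\fg}_0(K_e)\ \cong\ \Mod^{\fg}_e((\calU\frakg)^\lambda_S), \]
and such that the principal block of $\sfu_e$ is equivalent to the category of finite dimensional $\bbZ/2$-graded modules over the dual Koszul ring $K_e^!$.

The equivalence $\kappa$ sends graded lifts of the simple $\frakg$-modules with central character $(\lambda,e)$ to graded lifts of the indecomposable projective objects of this block.
\end{thm}

\begin{proof}
Normalize the $\calP_i$ as in Proposition \ref{prop:simples}, and write $L_i^{\gr}:=\calP_i$. Lemma \ref{lem:P}(ii) says that the groups of graded extensions satisfy
\[ \Ext^n_{A_S,\bbZ}(L_i^{\gr},L_j^{\gr}\langle m\rangle)=0\qquad\text{unless }n=m. \]
The algebra $A_S$ is finite over a positively graded polynomial ring, so the criterion \cite[Theorem 9.2.1]{Ri} applies. It provides a Koszul ring $K_e$, graded Morita equivalent to $A_S$, with
\[ K_e^!\ \cong\ \Ext^\bullet_{A_S}\Bigl(\bigoplus_iL_i,\bigoplus_iL_i\Bigr)^{\op}\ =\ B_e. \]
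The first equivalence now follows from \eqref{eq:BM}, and the second from Lemma \ref{lem:P}(i) and Proposition \ref{prop:generation}. The last assertion is part of Theorem \ref{thm:derived}.
\end{proof}

The Koszulity of $K_e$ is due to \cite{BM}; the new statement is the identification of its dual. For $e=0$ we have $S=\frakg$ and $\sfu_e=(\calU\frakg)_0$, and we recover \cite[Theorem 9.5.1]{Ri}.

\end{document}
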